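\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\TV}{\mathsf{TV}}
\newcommand{\Mix}{\mathsf{Mix}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\negl}{\mathrm{negl}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\diag}{diag}

\title{Sampling Polytopes and Computing Their Volume\\ in Subcubic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the running time of sampling and volume computation for an arbitrary polytope with $n$ inequalities. We show that a nearly uniform point can be generated with $\Ot(n^{2.5})$ arithmetic operations, with no warm start and no rounding. The volume can be estimated to relative error $\eps$ with $\Ot(n^{(3+\omega)/2}/\eps^2)\le\Ot(n^{2.69}/\eps^2)$ operations, where $\omega$ is the exponent of matrix multiplication. To our knowledge, these are the first subcubic algorithms for either problem. The total work for volume is less than the number of membership queries made by the best known oracle algorithm. Both results hold for exponential densities on polytopes.
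\end{abstract}

\section{Introduction}

Computing the volume of a polytope exactly is $\#$P-hard \cite{DF88}, but it can be approximated in randomized polynomial time by sampling \cite{DFK91}. Lowering the degree of this polynomial has guided the study of geometric random walks ever since. A natural benchmark is linear programming. A dense linear program with $n$ inequalities can be solved in $\Ot(n^{2.5})$ operations by Vaidya's method \cite{Vai89}, and in roughly the current matrix multiplication time by \cite{CLS21}. Sampling the same polytope has remained much slower.

\paragraph{Model and problems.}
The input is a bounded polytope and a vector $w\in\R^n$, which define
\[
P=\{x\in\R^n:Ax=b,\ x\ge0\},\qquad Z=\int_Pe^{-w\cdot x}\,dx,\qquad \pi=Z^{-1}e^{-w\cdot x}\big|_P .
\]
Here $A$ has full row rank and $dx$ is Lebesgue measure on $\{Ax=b\}$. Any polytope with $n$ inequalities takes this form in its slack variables. We are given a strictly positive point of $P$, which one linear program provides, and we scale the coordinates so that it is the all-ones vector $\one$. These changes of variables and their Jacobians cost $O(n^\omega)$. We are also given $R$ with $\|w\|_\infty\le R$ and $P\subset[0,R]^n$. The problems are (1) to sample from $\pi$ and (2) to estimate $Z$. When $w=0$, they are uniform sampling and volume computation.

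We count operations on real numbers. Unit cost is charged for arithmetic, comparison, rounding, $\exp$, $\log$, solving the scalar equation $t-\log t=a$, and drawing a uniform or Gaussian number. The notation $\Ot$ hides powers of $\log(nR/\eps)$. We fix $\omega\in(2,2.372)$ such that $n\times n$ matrices can be multiplied and inverted in $O(n^\omega)$ operations \cite{ADV25}.

\paragraph{Complexity through oracles.}
Building on Gaussian cooling \cite{CV18}, Kook and Vempala \cite{KV25} sample and integrate any logconcave function with $\Ot(n^{3.5})$ and $\Ot(n^{3.5}+n^3/\eps^2)$ evaluations, respectively. The term $n^{3.5}$ pays for isotropic rounding. Liu, Peng, Stepin and Tang \cite{LPST26} lowered it to $n^3$, and showed that this is nearly optimal for rounding that includes centering. Once the distribution is near-isotropic, a first sample takes $\Ot(n^{2.5})$ queries \cite{KV26}. These bounds count queries, each of which is a vector with $n$ coordinates. Answering one for a dense polytope costs $O(n^2)$ directly, or about $n$ when it can be amortized \cite{MV19}.

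\paragraph{Walks that use the inequalities.}
The Dikin walk \cite{KN12} avoids rounding by using the Hessian of a barrier as a local metric. Its weighted versions mix in a number of steps quadratic in the dimension \cite{CK26}, and it can be annealed in the manner of an interior-point method \cite{KV24}. See also the recent work \cite{GSTY26} on polytope sampling. Riemannian Hamiltonian Monte Carlo computes the volume of a polytope of dimension $\Theta(n)$ in time $\Ot(n^{\omega+5/3}/\eps^2)$, which is more than $n^4$ \cite{LV18}.

Billiard walks have cheaper steps. If the Gram matrix of the facet normals is stored, a reflection costs $O(n)$ \cite{CFTZ21}. Their accelerated relaxation \cite{EL26} is what drives the algorithm of \cite{LPST26}. Even so, isotropic rounding and volume estimation each use about $n$ samples, and a sample takes about $n$ reflections, so this combination stops at $n^3$.

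\emph{Can a general polytope be sampled, and its volume estimated, in less than cubic time?}

\subsection{Results}

We answer both questions in the affirmative.

\paragraph{Result 1: Sampling from scratch.}
Our sampler has the same exponent as Vaidya's algorithm.

\begin{thm}\label{thm:sample}
For any $\eps\in(0,1)$, a point whose law is within total variation distance $\eps$ of $\pi$ can be generated with $\Ot(n^{2.5})$ operations.
\end{thm}

The dependence on $R$ and $1/\eps$ is polylogarithmic. Since $\E_\pi[w\cdot X]\le\min_Pw\cdot x+n$, scaling up $w$ shows that this sampling problem contains high-accuracy linear programming.

\paragraph{Result 2: Volume and integration.}
Estimating $Z$ uses about $n/\eps^2$ samples from auxiliary distributions. We generate them in batches, at an average cost well below that of one dense matrix--vector product.

\begin{thm}\label{thm:volume}
For any $\eps\in(0,1)$, a number that lies in $[(1-\eps)Z,(1+\eps)Z]$ with probability at least $3/4$ can be computed with
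$\Ot(n^{(3+\omega)/2}/\eps^2)\le\Ot(n^{2.69}/\eps^2)$ operations.
\end{thm}

The exponential lifting of \cite{KV25} extends both theorems to logconcave functions on $P$ whose potential is a maximum of $O(n)$ affine functions.

\paragraph{Scope.}
The algorithms use the explicit description of $P$ and do not improve oracle bounds for general convex bodies. The parameter $n$ counts inequalities, so other methods may be preferable when the dimension is much smaller than $n$. We do not analyze bit complexity. Whether sampling is possible in matrix multiplication time remains open.

\subsection{Techniques and background}

\paragraph{Cooling a barrier.}
We multiply the target by $\prod_jx_j^\alpha$ and decrease $\alpha$ to about $1/n$. Annealing with a barrier appears in \cite{LV18,KV24}. In its typical region, the weighted distribution has curvature about $\alpha$ in the Dikin metric at its mean. This metric is determined by the $n$ coordinate means, and polylogarithmically many samples estimate them well enough. No covariance matrix is ever estimated.

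Put $\kappa=\max(1,\alpha^{-1/2})$. Halving $\alpha$ takes $\Ot(\sqrt n/\kappa)$ phases. Our sampler will use $\Ot(\kappa n)$ bounces per phase, at $O(n)$ operations each. The factors of $\kappa$ cancel, leaving $n^{2.5}$. This cancellation requires accelerated mixing, since a diffusive walk would pay $\kappa^2$.

\paragraph{Entropy decay for a bouncing particle.}
The sampler is an event-chain process with one clock per inequality \cite{PW12,BVD18}. The normal velocity is resampled at each bounce, as in \cite{MDS20}. Because the metric is learned from the chain's own history, the chain must forget polynomially many bits about that history in polylogarithmic time. A spectral gap is too weak for this, so we prove contraction of relative entropy.

The proof pairs the momentum with the displacement of the Brenier map, an idea used by Lu \cite{Lu26} for underdamped Langevin dynamics. Our process has random bounces whose rates blow up at the boundary. We show that their effect is absorbed by the Bregman divergence of the logarithmic barrier.

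\paragraph{Sharing the linear algebra.}
The Brascamp--Lieb inequality shows that the logarithms of the coordinate means move slowly in $\ell_2$, as they do along a central path. The Gram matrices can therefore be maintained by the lazy low-rank updates of interior-point methods \cite{Vai89,CLS21,LV21}.

For volume we run about $n$ particles together. During a short time window, each particle can bounce off only a few facets, and we follow it on those coordinates alone. The other coordinates of all particles are then recovered by matrix multiplication. Particles in different phases use different Gram matrices, but the low-rank updates let us apply all of these in $\Ot(n^\omega)$ time.

\subsection{Preliminaries}

Let $N=\max(n,R,1/\eps,N_0)$, $\Lambda=\lceil C_0\log N\rceil$ and $M=N^{100}$. The absolute constant $C_0$ is large, and $N_0$ is large in terms of $C_0$. A quantity is \emph{negligible}, written $\negl$, if it is at most $N^{O(1)}e^{-\Omega(\Lambda)}$ with implied constants independent of $C_0$. Thus negligible quantities can be made smaller than any fixed power of $1/N$. We write $|\cdot|$ for the Euclidean norm and $\lesssim$ for inequality up to an absolute constant. A law $\rho$ is \emph{$M$-warm} for $\nu$ if $\rho\le M\nu$.

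We use the following standard facts. In (F2)--(F4), $\nu\propto e^{-V}$ is a logconcave density on an affine space of dimension at most $n$.
\begin{itemize}
\item[(F1)] A real logconcave variable $X$ with standard deviation $\sigma$ satisfies $\P(|X-\E X|>t\sigma)\le e^{1-t}$. If $X\ge0$ and $\E X>0$, then $\sigma\le\E X$ and $\P(X\le t\,\E X)\lesssim t$ \cite{LV07,Gue99}.
\item[(F2)] $\Var_\nu V\le n$ \cite{FMW16}. Also $\E_\nu e^{(V-\min V)/2}\le2^n$, by dilating about a minimizer.
\item[(F3)] If $V$ is $C^2$ with $\nabla^2V\succ0$ in the interior of its domain, then $\Var_\nu f\le\E_\nu[\nabla f^\T(\nabla^2V)^{-1}\nabla f]$ \cite{BL76}.
\item[(F4)] If $\rho$ has a density and $\nu$ has compact convex support, there is a convex function whose gradient $T$ takes values in that support and pushes $\rho$ to $\nu$. Its Alexandrov Hessian $\nabla T$ satisfies $\rho=(\nu\circ T)\det\nabla T$ almost everywhere under $\rho$ \cite{McC97}.
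\item[(F5)] For the standard Gaussian $\gamma$, any law $\rho$, and any $\ell$-Lipschitz $h$, we have $\E_\rho h-\E_\gamma h\le\ell\sqrt{2\,\KL(\rho\,\|\,\gamma)}$ \cite{Tal96}.
\end{itemize}

\section{Sampling from barrier-weighted distributions}\label{sec:chain}

Throughout this section, fix $N^{-2}\le\alpha\le N^{10}$ and $\|\theta\|_\infty\le N^{10}$, and let
\[
\nu=\pi_{\alpha,\theta}\propto e^{-V}\big|_P,\qquad V(x)=\theta\cdot x-\alpha\sum_j\log x_j,\qquad z=\E_\nu X,\qquad\kappa=\max(1,\alpha^{-1/2}).
\]

\subsection{Frames and the bouncing process}

A \emph{frame} consists of a center $c\in P$ and a scale $d\in\R^n_{>0}$. Its Gram matrix is
\[
G=D-DA^\T(ADA^\T)^{-1}AD,\qquad D=\diag(d_j^2/\alpha).
\]
This is the inverse of the quadratic form $D^{-1}$ restricted to $\ker A$. In particular $G\preceq D$, and $G$ is monotone and homogeneous in $D$.

\begin{defn}\label{def:frame}
A frame is \emph{admissible} for $\nu$ if $V(c)\le\min_PV+n\Lambda$ and, for every $j$,
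\[
|\log(c_j/d_j)|\le1,\qquad|\log(c_j/z_j)|\le1,\qquad|c_j-z_j|\le\tfrac12\Lambda^2\sqrt{G_{jj}}.
\]
\end{defn}

\begin{lem}\label{lem:moments}
We have $1/z_j\le\E_\nu[1/X_j]\le N^{O(1)}$. If $|\log(d_j/z_j)|\le2$ for all $j$, then $\Var_\nu X_j\le\Lambda^2G_{jj}$.
\end{lem}
\begin{proof}
Apply the divergence theorem to $(x-\one)e^{-V}$ on homothetic copies of $P$ that increase to $P$. This gives $\E[\nabla V(X)\cdot(X-\one)]\le n$, that is,
$\alpha\sum_j\E[1/X_j]\le n+\alpha n-\theta\cdot(z-\one)$.
The first claim follows by Jensen's inequality. For the second, the inverse of $\nabla^2V(x)$ on $\ker A$ is at most $\max_k(x_k/d_k)^2\,G$. By (F1), $\E\max_k(X_k/d_k)^2\le\Lambda^2$. Now apply (F3).
\end{proof}

\paragraph{Rescaling.}
Fix an admissible frame and pass to the coordinates $y=D^{-1/2}x$, keeping the names $\nu,V,c$. Let $L=D^{-1/2}\ker A$. The orthogonal projection onto $L$ is $\Pi=D^{-1/2}GD^{-1/2}$. Put $a_j=\Pi e_j$, so $|a_j|\le1$. If $a_j=0$, then $y_j$ is constant and we ignore the index $j$. In these coordinates $\sqrt\alpha/e\le c_j\le e\sqrt\alpha$, and the polytope has diameter $N^{O(1)}$.

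Call $y$ \emph{typical} if, for all $j$,
\begin{equation}\label{eq:typical}
e^{-\Lambda}\sqrt\alpha\le y_j\le\Lambda\sqrt\alpha\qquad\text{and}\qquad|y_j-c_j|\le\Lambda^2|a_j|.
\end{equation}
By (F1) and Lemma~\ref{lem:moments}, the atypical points have negligible $\nu$-measure. We split the potential as
\[
V(y)=F\cdot y+\sum_j\phi_j(y_j)+\text{const},\qquad\phi_j(t)=\alpha\,(t/c_j-\log t),\qquad F=\Pi\nabla V(c).
\]
Each $\phi_j$ is minimized at $c_j$, and $|F|\le N^{O(1)}$.

\paragraph{The process.}
The state is a position $y$ and a momentum $p\in L$. Between bounces, $\dot y=p$ and $\dot p=-F$. Index $j$ triggers a bounce at rate
\[
(\phi_j'(y_j)\,p_j)_+=|\phi_j'(y_j)|\,|a_j|\,(v_j\cdot p)_+,\qquad v_j:=\operatorname{sign}(y_j-c_j)\,\frac{a_j}{|a_j|}.
\]
At such a bounce, draw $\zeta$ from the Rayleigh density $te^{-t^2/2}$ on $t>0$ and set
\[
p\leftarrow p-(v_j\cdot p+\zeta)\,v_j .
\]
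A \emph{flight} draws $p$ from the standard Gaussian $\gamma$ on $L$, runs the process for an independent exponential time of mean one, and returns the position. The routine $\Mix$ performs $\Lambda^9$ consecutive flights.

\begin{lem}\label{lem:invariant}
Started from $\nu\otimes\gamma$, the process is defined for all times and has law $\nu\otimes\gamma$ at each time. Its mean bounce rate is at most $N^{O(1)}$.
\end{lem}
\begin{proof}
Consider a path on $[0,t]$ with finitely many bounces, with indices $j_l$, incoming normal speeds $s_l$ and outgoing normal speeds $\zeta_l$. In terms of the initial state, the bounce times and the $\zeta_l$, its density is proportional to
\[
e^{-V(y(0))-|p(0)|^2/2}\ \prod_l\Bigl(|\phi'_{j_l}|\,|a_{j_l}|\,s_l\,\zeta_l\,e^{-\zeta_l^2/2}\Bigr)\ \exp\Bigl(-\sum_j\int(d\phi_j)_+\Bigr).
\]
Along the path, $V+|p|^2/2$ changes by $\sum_j\int d\phi_j+\sum_l(\zeta_l^2-s_l^2)/2$. Hence the density is unchanged when time and momentum are reversed. This reversal preserves Lebesgue measure on the parameters, because the flow preserves volume and a bounce exchanges $s_l$ with $\zeta_l$.

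It follows that the law at time $t$, restricted to such paths, is at most $\nu\otimes\gamma$. The mean bounce rate under $\nu\otimes\gamma$ is at most $N^{O(1)}$ by Lemma~\ref{lem:moments}, so bounces do not accumulate. The boundary cannot be reached with finitely many bounces, since $\phi_j(t)\to\infty$ as $t\to0$. Thus no mass is lost, and the law equals $\nu\otimes\gamma$.
\end{proof}

In particular, an $M$-warm start remains $M$-warm at all times.

\subsection{Convergence rate}

For a random variable $O$ with finitely many values, write
$\mathcal H(Y\mid O)=\E_O\,\KL(\law(Y\mid O)\,\|\,\nu)$.
This quantity measures both the distance of $Y$ from stationarity and its dependence on $O$.

\begin{lem}[Entropy contraction]\label{lem:entropy}
Suppose $\law Y$ is $M$-warm for $\nu$. Let $Y'$ be the result of one flight from $Y$, using randomness independent of $(O,Y)$. Then
\[
\mathcal H(Y'\mid O)\le\Bigl(1-\frac1{300\Lambda^7}\Bigr)\mathcal H(Y\mid O)+\negl .
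\]
\end{lem}
Only the marginal law of $Y$ is assumed to be warm. Its conditional laws may be far from $\nu$.

\begin{proof}
Let $(y,p)$ be the state at the end of the flight. Set $H=\mathcal H(y\mid O)$ and
\[
K(O,y)=\KL(\law(p\mid O,y)\,\|\,\gamma).
\]
By Lemma~\ref{lem:invariant}, data processing and the chain rule, $H+\E K\le\mathcal H(Y\mid O)$. It therefore suffices to prove
\begin{equation}\label{eq:goal}
H\le250\,\Lambda^7\,\E K+\negl .
\end{equation}

\emph{Step 1: Transport.} For each value of $O$, let $T$ be the map in (F4) from $\law(y\mid O)$ to $\nu$. Derivatives and determinants are taken on $L$. Define
\[
u=y-T(y)\in L,\qquad r_j=T_j(y)/y_j,\qquad b_j=1-y_j/c_j<1 .
\]
Then $\phi_j'(y_j)u_j=\alpha b_j(r_j-1)$. The change of variables in (F4) gives
\begin{equation}\label{eq:H}
\begin{split}
H&=\E\bigl[\log\det\nabla T+V(y)-V(T)\bigr]\\
&=\E\Bigl[\log\det\nabla T+F\cdot u+\alpha\sum_j\bigl(\log r_j-(1-b_j)(r_j-1)\bigr)\Bigr].
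\end{split}
\end{equation}

\emph{Step 2: A test function.} Let $q(t)=t_+(t+\sqrt{\pi/2})$. This function is nonnegative and has mean one under the standard Gaussian. Write $q_j=q(v_j\cdot p)$. If $T$ is smooth, then since $\E\zeta=\sqrt{\pi/2}$, the generator $\mathcal L$ of the process acts on $g=p\cdot u$ by
\[
\mathcal Lg=p^\T(I-\nabla T)p-F\cdot u-\alpha\sum_jb_j(r_j-1)q_j .
\]
The duration of the flight is exponential with mean one, and $g$ has mean zero at its start. Dynkin's formula thus gives $\E g=\E\mathcal Lg$ at its end.

For general $T$, apply this identity to mollifications of $T$. They are uniformly bounded and converge to $T$ almost everywhere. Their derivatives are positive semidefinite and converge to $\nabla T$ almost everywhere. Fatou's lemma applies to $p^\T\nabla T\,p$. Dominated convergence applies to all other terms, by warmness and Lemma~\ref{lem:moments}. We obtain $\E g\le\E\mathcal Lg$. Combining this with \eqref{eq:H},
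\begin{equation}\label{eq:main}
\begin{split}
H\le{}&\E\bigl[p^\T(I-\nabla T)p+\log\det\nabla T\bigr]-\E[p\cdot u]\\
&+\alpha\sum_j\E\bigl[\log r_j-(1-b_j+b_jq_j)(r_j-1)\bigr].
\end{split}
\end{equation}
The first integrand is twice the log-density of $\mathcal N(0,(\nabla T)^{-1})$ relative to $\gamma$, evaluated at $p$. By Gibbs' inequality, its expectation is at most $2\,\E K$.

\emph{Step 3: Truncation.} Let $\mathcal E$ be the event that both $y$ and $T(y)$ are typical. Averaged over $O$, the state $(y,p)$ is $M$-warm for $\nu\otimes\gamma$, and $T(y)$ has law $\nu$. So $\P(\mathcal E^c)$ is negligible. By Cauchy--Schwarz, any variable with second moment $N^{O(1)}$ has negligible expectation on $\mathcal E^c$.

Put $\bar r_j=\min(r_j,3\Lambda)$. We replace the factor $r_j-1$ in \eqref{eq:main} by $\bar r_j-1$. If $b_j\ge0$, its coefficient $1-b_j+b_jq_j$ is nonnegative, so the right side can only increase. If $b_j<0$, then $y_j>c_j$, so $r_j\le N^{O(1)}$ always and $r_j\le e\Lambda$ on $\mathcal E$. In this case the change is negligible. Hence
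\begin{equation}\label{eq:truncated}
H\le2\,\E K+\E\Bigl[-\alpha\sum_j(\bar r_j-1-\log r_j)-p\cdot u-\alpha\sum_jb_j(\bar r_j-1)(q_j-1)\Bigr]+\negl .
\end{equation}
Every term in the bracket now has second moment $N^{O(1)}$; for $\log r_j$ this uses (F1). We may therefore restrict the expectation to $\mathcal E$. At negligible cost we may also replace $q_j-1$ by $\tilde q(v_j\cdot p)$, where $\tilde q(t)$ is $q(\min(t,\Lambda))$ minus its Gaussian mean. The function $\tilde q$ is $3\Lambda$-Lipschitz.

\emph{Step 4: Absorbing the errors.} Work on $\mathcal E$ and let $S=\alpha\sum_j(\bar r_j-1)^2$. We claim that
\begin{equation}\label{eq:S}
\alpha\sum_j(\bar r_j-1-\log r_j)\ge\frac S{6\Lambda},\qquad|u|\le\Lambda\sqrt S .
\end{equation}
If $r_j\le3\Lambda$, use $r-1-\log r\ge(r-1)^2/(2\max(1,r))$ and $|u_j|=y_j|r_j-1|$. If $r_j>3\Lambda$, use $\log r_j\le\Lambda+\log\Lambda\le(3\Lambda-1)/2$ and $|u_j|\le T_j\le\Lambda\sqrt\alpha$. This proves \eqref{eq:S}.

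For fixed $(O,y)$, the remaining terms form the function
\[
h(p)=-p\cdot u-\alpha\sum_jb_j(\bar r_j-1)\,\tilde q(v_j\cdot p),
\]
which has mean zero under $\gamma$. Its gradient is $-u-\Pi\xi$ for a vector $\xi\in\R^n$ with
\[
|\xi_j|\le\frac{3\Lambda\,\alpha\,|b_j|\,|\bar r_j-1|}{|a_j|}\le3e\Lambda^3\sqrt\alpha\,|\bar r_j-1| .
\]
Here we used $|b_j|\le e\Lambda^2|a_j|/\sqrt\alpha$, which follows from \eqref{eq:typical}. Thus $h$ is $9\Lambda^3\sqrt S$-Lipschitz, and (F5) gives
\[
\E[h(p)\mid O,y]\le9\Lambda^3\sqrt{2SK}\le\frac S{6\Lambda}+243\,\Lambda^7K .
\]
The terms in $S$ cancel in \eqref{eq:truncated}, which proves \eqref{eq:goal}.
\end{proof}

\subsection{Complexity of implementing a flight}

\begin{lem}\label{lem:bounces}
Let $n^{-1/2}\le\tau\le1$, and run the process for time $\tau$ from a law that is $M$-warm for $\nu\otimes\gamma$. Except with negligible probability,
\begin{enumerate}
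\item[(a)] there are $\Ot(\kappa n\tau)$ bounces, and
\item[(b)] $\|p\|_\infty\le2\Lambda$ at all times.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Call a bounce of index $j$ \emph{deep} if $y_j<c_j/2$, and \emph{shallow} otherwise. When $y$ is typical and $\|p\|_\infty\le\Lambda$, shallow bounces occur at total rate $O(n\Lambda^3)$. Their rate is always at most $N^{O(1)}|p|$, so the expected number in all other states is negligible. A Poisson tail bound shows that there are $\Ot(n\tau)$ shallow bounces.

For deep bounces, consider $Q=p\cdot(y-c)$. Since $y-c\in L$, a bounce of index $j$ decreases $Q$ by $(v_j\cdot p+\zeta)|y_j-c_j|/|a_j|\ge0$. For a deep bounce, this is at least $\zeta/(2e\kappa)$. Therefore
\[
\frac1{2e\kappa}\sum_{\rm deep}\zeta\le|Q(0)|+|Q(\tau)|+\int_0^\tau\bigl(|p|^2-F\cdot(y-c)\bigr)\,dt .
\]
By \eqref{eq:typical} and the Gaussian tail, $|Q(0)|$ and $|Q(\tau)|$ are at most $\Lambda^3\sqrt n$ except with negligible probability. For typical $y$,
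\[
-F\cdot(y-c)=V(c)-V(y)+\sum_j\bigl(\phi_j(y_j)-\phi_j(c_j)\bigr)\lesssim n\Lambda^5 ,
\]
because $t-1-\log t\lesssim\Lambda(t-1)^2$ for $t\ge e^{-\Lambda-1}$. Times at which $y$ is atypical or $|p|^2>n\Lambda$ contribute a negligible expectation to the integral. Since $\sqrt n\le n\tau$, we get $\sum_{\rm deep}\zeta=\Ot(\kappa n\tau)$.

The values of $\zeta$ at successive deep bounces are independent Rayleigh variables. The first $k$ of them sum to at least $k$ except with probability $e^{-\Omega(k)}$. This proves (a).

(b) Let $t_0=1/(1+|F|)$. Suppose $\|p\|_\infty>2\Lambda$ at some time. Then $\|p\|_\infty>\Lambda$ holds initially, or just after a bounce, or throughout an interval of length $t_0$. The first and third events have negligible probability by warmness and Markov's inequality.

Under the stationary process, the momentum just after a bounce has a Gaussian tangential part and a Rayleigh normal part. So the expected number of bounces of the second kind is at most $M\cdot N^{O(1)}e^{-\Omega(\Lambda^2)}$, by Lemma~\ref{lem:invariant}.
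\end{proof}

\begin{thm}\label{thm:mix}
Suppose we have an admissible frame and its Gram matrix. Let $\law Y$ be $M$-warm for $\nu$, and let $O$ take at most $\exp(N^{10})$ values. Let $Y'=\Mix(Y)$, using randomness independent of $(O,Y)$. Then
\[
\|\law(O,Y')-\law O\otimes\nu\|_\TV\le\negl .
\]
Except with negligible probability, $\Mix$ uses $\Ot(\kappa n^2)$ operations.
\end{thm}
\begin{proof}
Initially $\mathcal H(Y\mid O)\le N^{10}+\log M$. Apply Lemma~\ref{lem:entropy} to each of the $\Lambda^9$ flights, and then Pinsker's inequality.

To simulate the process, give each index an exponential clock of mean one. Index $j$ bounces when the positive variation of $\phi_j(y_j(t))$ exhausts its clock, and then receives a new clock. Between bounces, $y_j(t)$ is quadratic in $t$, so $\phi_j(y_j(t))$ has $O(1)$ monotone pieces. Its next bounce time is thus found in $O(1)$ operations.

A bounce changes $p$ by a multiple of one column of $\Pi$. Each bounce therefore costs $O(n)$ in total. Computing $F$, or drawing $p$ by applying $\Pi$ to a standard Gaussian vector, costs $O(n^2)$. The total duration is $\Ot(1)$ except with negligible probability, and Lemma~\ref{lem:bounces}(a) completes the proof.
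\end{proof}

\section{Sampling from scratch via barrier cooling}\label{sec:cooling}

We return to the original coordinates $x$.

\subsection{The annealing schedule}

Let $\eta>0$ be a small absolute constant, and let $\alpha_*=1/(n\Lambda)$. We move the parameters $(\alpha,\theta)$ along four segments, shortening the last step of each as needed.
\begin{enumerate}
\item[I.] $(\beta,\beta\one)$, with $\beta$ decreasing from $N^{10}$ to $1$ by factors of $1-\eta/\sqrt n$.
\item[II.] $(1,\beta\one)$, with $\beta$ decreasing from $1$ to $N^{-4}$ by factors of $1-\eta/\sqrt n$.
\item[III.] $(1,\beta w)$, with $\beta$ increasing from $N^{-4}$ to $1$ by factors of $1+\eta/\sqrt n$.
\item[IV.] $(\alpha,w)$, with $\alpha$ decreasing from $1$ to $\alpha_*$ in steps of $\eta\min(\alpha,\sqrt{\alpha/n})$.
\end{enumerate}
Call the resulting distributions $\nu_1,\dots,\nu_J$, and let $\nu_0=\nu_1$. Write $V_i$, $Z_i$ and $z^i$ for their potentials, normalizing constants and means. We call $i$ a \emph{phase}.

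Group the phases into $O(\log N)$ \emph{stages}, within each of which $\alpha$ and $\beta$ change by at most a factor of two. Within a stage, $\kappa$ is fixed up to a constant factor, and the number of phases is
\begin{equation}\label{eq:m}
m=O(1+\sqrt n/\kappa)=\Ot(\sqrt n/\kappa).
\end{equation}

\begin{lem}\label{lem:path}
Consecutive distributions satisfy $\chi^2(\nu_i\,\|\,\nu_{i+1})\le1$, $\chi^2(\nu_{i+1}\,\|\,\nu_i)\le1$, and
\[
\|\log z^{i+1}-\log z^i\|_\infty\le\tfrac12,\qquad|\log z^{i+1}-\log z^i|\lesssim\kappa .
\]
Moreover, $\E_\pi X_j\ge N^{-O(1)}$ for every $j$.
\end{lem}
\begin{proof}
Let $U=V_{i+1}-V_i$, and let $\nu^s\propto e^{-V_i-sU}$ for $s\in[-1,2]$. Each $\nu^s$ has the form $\pi_{\alpha,\theta}$, so (F3) gives
\begin{equation}\label{eq:BL}
\Var f\le\frac1\alpha\sum_j\E\bigl[X_j^2(\partial_jf)^2\bigr].
\end{equation}
In particular, $\Var(\sum_j\log X_j)\le n/\alpha$.

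We claim that $\Var_{\nu^s}U\le1/4$. In segment I this follows from (F2), and in segment IV from the last bound. In segments II and III, those two bounds together give $\Var(\theta\cdot X)\le4n$, which suffices. In the step from II to III, $|U|\le2/N$ on $P$.

Thus $s\mapsto\log\int e^{-V_i-sU}$ has second derivative at most $1/4$. Its second differences at $0$ and $1$ are the two values of $\log(1+\chi^2)$, proving the first assertion.

The mean $z$ of $\nu^s$ satisfies $\frac{d}{ds}\log z_j=-\Cov(X_j/z_j,U)$. By (F1), this is at most $1/2$ in absolute value. For a unit vector $\xi$, (F1) and \eqref{eq:BL} give $\Var(\sum_j\xi_jX_j/z_j)\le2/\alpha$. This proves the $\ell_2$ bound.

The same calculation for $\pi_{\alpha,w}$ gives $|\frac d{d\alpha}\log z_j|\le\sqrt{n/\alpha}$. The integral of this bound over $(0,\alpha_*]$ is at most one. The last assertion now follows from Lemma~\ref{lem:moments}.
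\end{proof}

\paragraph{Initialization.}
Let $\beta_0=N^{10}$, and let $\Pi_0$ be the orthogonal projection onto $\ker A$. For $|u|\le\sqrt{n\Lambda/\beta_0}$,
\[
V_1(\one+u)=\beta_0n+\beta_0|u|^2/2+O(N^{-3}).
\]
Convexity and (F2) show that the mass outside this ball is negligible. So $\nu_0$ is within $O(N^{-3})$ of $\mathcal N(\one,\Pi_0/\beta_0)$ in total variation, and $Z_1$ is given by the Gaussian integral up to relative error $O(N^{-3})$.

\paragraph{The algorithm.}
To \emph{record} a point means to store its coordinates rounded to multiples of $N^{-C_1}$, for a large absolute constant $C_1$. In phase $0$, draw $\Lambda^3+1$ points from the Gaussian above. Record all but the last, which we call $X^0$. For $i=1,\dots,J$, do the following.
\begin{enumerate}
\item Let $c^i$ be the average of the records of phase $i-1$, projected orthogonally onto $\{Ax=b\}$.
\item Compute the scale $d^i$ and the Gram matrix $G_i$ as in \S\ref{ssec:frames}.
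\item Starting from $X^{i-1}$, call $\Mix$ for $\nu_i$ with this frame $\Lambda^3+1$ times in succession. Record every output but the last, which we call $X^i$.
\end{enumerate}
The algorithm declares failure if an operation is undefined or its time budget is exceeded.

\subsection{Maintaining the frames}\label{ssec:frames}

We use a dyadic update rule of the kind found in \cite{LV21}. Renumber the phases of one stage as $0,\dots,m-1$. Set $d^0=c^0$ and compute $G_0$ directly. For $i>0$, let $2^k$ be the largest power of two dividing $i$. We call $k$ the \emph{level} of $i$, and $i'=i-2^k$ its \emph{parent}. Define
\[
S_i=\{j:|\log(c^i_j/c^{i'}_j)|>3/\Lambda\},\qquad
d^i_j=\begin{cases}c^i_j&j\in S_i,\\ d^{i'}_j&j\notin S_i.\end{cases}
\]
A phase has at most $\log_2m+1\le\Lambda/3$ ancestors, so
\begin{equation}\label{eq:dc}
\|\log d^i-\log c^i\|_\infty\le1 .
\end{equation}

\begin{lem}\label{lem:maintain}
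Suppose $\|\log c^i-\log z^{i-1}\|_\infty\le1/\Lambda$ throughout a stage, where $z^{i-1}$ is the mean of the preceding phase.
\begin{enumerate}
\item[(a)] The Gram matrices of the stage can be computed, each as soon as its center is known, with $\Ot(n^{2.5})$ operations in total.
\item[(b)] Afterwards, given $\Ot(\sqrt n)$ vectors for each phase, every vector can be multiplied by the Gram matrix of its phase with $\Ot(n^\omega)$ operations in total.
\end{enumerate}
\end{lem}
\begin{proof}
Let $r_k=\min(n,\lceil\kappa^24^k\rceil)$, and let $i$ have level $k$. Each $j\in S_i$ satisfies $|\log(z_j^{i-1}/z_j^{i'-1})|\ge1/\Lambda$. By Lemma~\ref{lem:path}, the vector of these differences has norm $O(\kappa2^k)$. Hence $|S_i|=\Ot(r_k)$. By \eqref{eq:m}, there are $\Ot(\sqrt{n/r_k})$ phases of level $k$.

The matrix $B_i=\alpha_iG_i$ depends only on $d^i$. Write $S=S_i$ and $\Delta=\diag\bigl((d^i_j)^{-2}-(d^{i'}_j)^{-2}\bigr)_{j\in S}$. The Woodbury formula on $\ker A$ gives
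\begin{equation}\label{eq:woodbury}
B_i=B_{i'}-(B_{i'})_{:,S}\,\bigl(\Delta^{-1}+(B_{i'})_{S,S}\bigr)^{-1}\,(B_{i'})_{S,:}\,.
\end{equation}
Using square blocks of side $r_k$, this update costs $\Ot(n^2r_k^{\omega-2})$. Level $k$ therefore costs $\Ot(n^{2.5}r_k^{\omega-2.5})\le\Ot(n^{2.5})$, which proves (a).

For (b), store the factors in \eqref{eq:woodbury}. Each $B_i$ equals $B_0$ minus the corrections on the path from $0$ to $i$. Applying $B_0$ to all $\Ot(n)$ vectors costs $\Ot(n^\omega)$.

A correction of level $k$ is used by at most $2^k$ phases, and hence by $\Ot(\sqrt{r_kn})$ vectors. Applying it to them with blocks of side $r_k$ costs $\Ot((n/r_k)^{3/2}r_k^\omega)$. The whole level costs $\Ot(n^2r_k^{\omega-2})\le\Ot(n^\omega)$.
\end{proof}

\subsection{Final guarantee}

Replacing the Gaussian draws of phase $0$ by exact samples from $\nu_0$ costs $\Ot(N^{-3})\le\eps/20$ in total variation. We make this replacement for the rest of the paper. In the \emph{ideal experiment}, every call to $\Mix$ in phase $i$ is also replaced by a fresh sample from $\nu_i$.

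\begin{lem}\label{lem:ideal}
In the ideal experiment, all frames are admissible and the hypothesis of Lemma~\ref{lem:maintain} holds, except with negligible probability. In the algorithm, after each call to $\Mix$, the joint law of the records and the current point is within $N^{-90}$ of its ideal law.
\end{lem}
\begin{proof}
Consider the ideal experiment. Let $\bar x$ be the average of the $\Lambda^3$ samples from $\nu_{i-1}$ before rounding. By (F1) and Bernstein's inequality, $\|\log\bar x-\log z^{i-1}\|_\infty\le1/(2\Lambda)$ except with negligible probability.

We have $c^i-\bar x=\Pi_0\xi$ with $|\xi|\le\sqrt nN^{-C_1}$, and all coordinate means are at least $N^{-O(1)}$. So for large $C_1$, $\|\log c^i-\log z^{i-1}\|_\infty\le1/\Lambda$. Together with \eqref{eq:dc} and Lemma~\ref{lem:path}, this gives the two logarithmic conditions of Definition~\ref{def:frame}.

By Lemma~\ref{lem:path}, events that are negligible under $\nu_i$ are negligible under $\nu_{i-1}$. Hence, by (F1) and (F2), each of the samples satisfies
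\[
|X_j-z^i_j|\le\tfrac14\Lambda\sqrt{\Var_{\nu_i}X_j}\quad\text{for all }j,\qquad V_i(X)\le\min V_i+\tfrac12n\Lambda,
\]
except with negligible probability. These conditions are convex, so $\bar x$ satisfies them too. Since $G_i\succeq N^{-O(1)}\Pi_0$, rounding changes coordinate $j$ by at most $\sqrt{(\Pi_0)_{jj}}\,|\xi|\le\sqrt{(G_i)_{jj}}$. It changes $V_i$ by at most one. Lemma~\ref{lem:moments} now gives admissibility.

For the second assertion, we induct over the calls. Suppose the records and current point have their ideal law just before a call in phase $i$. Condition on the records of earlier phases, which determine the frame.

If this is the first call of the phase, the point has law $\nu_{i-1}$, because $X^{i-1}$ was not recorded. By the $\chi^2$ bound and Markov's inequality, this law is within $O(1/M)$ of an $M$-warm law for $\nu_i$. For any later call, the point has law $\nu_i$. In either case, apply Theorem~\ref{thm:mix} with $O$ equal to the records of the current phase. The call adds an error of $O(1/M)+\negl$, and there are fewer than $N$ calls.
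\end{proof}

To remove the last of the barrier, define
\[
W(x)=\prod_j(N/x_j)^{\alpha_*}\ge1,\qquad\overline W=\min(W,e).
\]
Then $\pi\propto W\nu_J$. We have $W\le e$ whenever $\min_jx_j\ge Ne^{-\Lambda}$. By Lemma~\ref{lem:path} and (F1),
\begin{equation}\label{eq:last}
\pi(W>e)\le\negl .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:sample}]
Run the algorithm, and accept $X^J$ with probability $\overline W(X^J)/e\ge1/e$. After a rejection, call $\Mix$ again and repeat, for at most $\Lambda$ trials. Treating the outcomes of the trials as records, Theorem~\ref{thm:mix} lets us replace each new candidate by an independent sample from $\nu_J$. The accepted point then has law proportional to $\overline W\nu_J$. By \eqref{eq:last}, this is negligibly far from $\pi$.

A stage makes $\Ot(\sqrt n/\kappa)$ calls to $\Mix$, each costing $\Ot(\kappa n^2)$. Its frames cost $\Ot(n^{2.5})$. The final trials have $\kappa=\Ot(\sqrt n)$, so they also cost $\Ot(n^{2.5})$. By Lemma~\ref{lem:ideal}, all errors and the probability of exceeding these bounds sum to less than $\eps$.
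\end{proof}

\section{Application: Volume and integration}\label{sec:volume}

We use the telescoping product
\begin{equation}\label{eq:product}
Z=Z_1\cdot\prod_{i=1}^{J-1}\E_{\nu_i}\bigl[e^{V_i-V_{i+1}}\bigr]\cdot N^{-\alpha_*n}\,\E_{\nu_J}W .
\end{equation}
A stage with $m$ phases needs about $m/\eps^2$ samples in each phase. Generating these one at a time would cost $\Ot(n^3/\eps^2)$.

\subsection{Simulating many flights together}

\begin{lem}\label{lem:batch}
Consider a stage with $m$ phases and admissible frames, prepared as in Lemma~\ref{lem:maintain}. Suppose $m$ calls to $\Mix$ are requested in each phase $i$, each from a point whose law, given the frame of that phase, is $\nu_i$. All these calls can be simulated with $\Ot(n^{(3+\omega)/2})$ operations in expectation. The simulation is exact except with negligible probability.
\end{lem}
\begin{proof}
Let $\tau=n^{-(3-\omega)/2}\in[n^{-1/2},1]$. Draw the flight durations in advance, and cut each flight into windows of length at most $\tau$. Except with negligible probability, each particle has $\Ot(1/\tau)$ windows. In one round, we advance each of the $m^2=\Ot(n/\kappa^2)$ particles through its next window. We describe this for one particle, in its rescaled coordinates.

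\emph{Active indices.} At the start of the window, draw fresh exponential clocks $E_j$. By memorylessness, this does not change the law of the process. Let
\[
h_j=2\Lambda\tau\,\sup\{|\phi_j'(t)|:|t-y_j|\le2\Lambda\tau\},
\]
with $h_j=\infty$ if $y_j\le2\Lambda\tau$. Call $j$ \emph{active} if $E_j\le h_j$. When $\|p\|_\infty\le2\Lambda$ throughout the window, only active indices can bounce. By Lemma~\ref{lem:bounces}(b), this condition fails with negligible probability.

The position at the start of the window has law $\nu_i$, so (F1) gives $\P(y_j\le t\sqrt\alpha)\lesssim t$. If $y$ is typical and $y_j\ge4\Lambda\tau$, the formula $|\phi_j'(t)|=\alpha|t-c_j|/(c_jt)$ shows that $h_j\lesssim\Lambda^3\tau\sqrt\alpha/y_j$. Consequently,
\[
\P(j\text{ is active})\lesssim\P(y_j\le4\Lambda\tau)+\E\min\bigl(1,\Lambda^3\tau\sqrt\alpha/y_j\bigr)+\negl=\Ot(\kappa\tau).
\]

\emph{Within the window.} Follow only the active coordinates of $y$ and $p$. A bounce of index $j$ is determined by $y_j$, $p_j$, $\Pi_{jj}$ and $\zeta$, and changes $p_k$ by a multiple of $\Pi_{kj}$. Its cost is therefore proportional to the number of active indices.

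Stop with failure if the number of bounces exceeds the bound in Lemma~\ref{lem:bounces}(a). The expected cost of the window is then $O(n)+\Ot((\kappa n\tau)^2)$.

\emph{At the end of the window.} Suppose the window has length $t$, and the bounce at time $t_l$ added $s_la_{j_l}$ to the momentum. The full state is
\begin{align*}
p(t)&=p(0)-tF+\Pi\sum_ls_le_{j_l},\\
y(t)&=y(0)+tp(0)-\tfrac12t^2F+\Pi\sum_l(t-t_l)s_le_{j_l}.
\end{align*}
These formulas, together with computing $F$ and drawing any new momentum, require $O(1)$ products with $\Pi$ per particle. Since $\Pi$ is a diagonal rescaling of the Gram matrix, Lemma~\ref{lem:maintain}(b) performs all the products of one round in $\Ot(n^\omega)$ operations.

The expected total cost is
\[
\Ot\Bigl(\frac1\tau\Bigl(n^\omega+\frac n{\kappa^2}\,(\kappa n\tau)^2\Bigr)\Bigr)=\Ot\Bigl(\frac{n^\omega}\tau+n^3\tau\Bigr)=\Ot(n^{(3+\omega)/2}).\qedhere
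\]
\end{proof}

\subsection{Final guarantee}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Run barrier cooling once, keeping the frames, the Gram matrices and the points $X^i$. Let $s=O(\log N)$ be the number of stages, and put $B=\lceil100s/\eps^2\rceil$. For each stage, run $B$ batches of Lemma~\ref{lem:batch}, starting every particle of phase $i$ at $X^i$. A phase in a stage of length $m$ thus receives $mB$ outputs.

For each output, record the logarithm of the corresponding integrand in \eqref{eq:product}, using $\overline W$ in place of $W$ in phase $J$. Clip this value to $[-N^{C_1},N^{C_1}]$ and round it to a multiple of $N^{-C_1}$. Clipping occurs with negligible probability under $\nu_i$, and rounding changes the final product by a factor $1\pm O(N^{1-C_1})$. Estimate each expectation in \eqref{eq:product} by its empirical mean, and $Z_1$ by the Gaussian integral.

\emph{Dependence of the samples.} First suppose the flights are simulated exactly. Fix one of the new calls, in phase $i$. By Lemma~\ref{lem:ideal}, up to an error of $N^{-90}+\negl$, its frame is admissible and $X^i$ has law $\nu_i$ given that frame. Let $O$ be the list of records from all the other new calls, in all phases. It takes at most $\exp(N^{10})$ values, and the randomness of the chosen call is independent of $(O,X^i)$.

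By Theorem~\ref{thm:mix}, replacing the output of this call by an independent sample from $\nu_i$ changes the joint law of the new records by $O(N^{-90})$. There are fewer than $N^4$ new records. Replacing them one by one shows that their joint law is within $N^{-80}$ of the law obtained from independent exact samples. Using the batched simulation adds an error of at most $N^{-80}$, by Lemmas~\ref{lem:ideal} and~\ref{lem:batch}.

\emph{Accuracy.} With independent exact samples, each integrand has relative variance at most one. For $i<J$ this is Lemma~\ref{lem:path}, and for $i=J$ it follows from $1\le\overline W\le e$. The product of the empirical means therefore has relative variance at most
\[
\prod_{\rm stages}\Bigl(1+\frac1{mB}\Bigr)^m-1\le e^{s/B}-1\le\frac{\eps^2}{90}.
\]
By Chebyshev's inequality, it is within a factor $1\pm\eps/2$ of its mean with probability at least $0.95$. By \eqref{eq:last}, using $\overline W$ introduces negligible relative bias. The remaining relative errors are $O(N^{-3})$.

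\emph{Running time.} Cooling costs $\Ot(n^{2.5})$. Outside the failure events already counted, the $sB$ batches cost $\Ot(n^{(3+\omega)/2}/\eps^2)$ in expectation. Stop if they exceed twenty times this bound, which has probability at most $0.05$ by Markov's inequality. Including the initialization error, the total probability of failure is less than $1/4$.
\end{proof}

\end{document}
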